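\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,tabularx}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Hloc}{H^1_{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
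\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On Cassels' divisibility question for the Shafarevich--Tate group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$. Cassels asked in 1962 whether the elements of $\Sha(E/K)$ are divisible by every integer $m$ in the Weil--Ch\^atelet group $H^1(K,E)$. Tate proved this for prime $m$, and Creutz found counterexamples for $m=4$ and $m=9$. We decide all remaining $m$: divisibility holds for every $E$ and $K$ if and only if $m$ is squarefree. For powers of a prime $p\ge5$ we determine which restrictions on the Galois image guarantee divisibility, and we show that the failure of divisibility can have arbitrarily large order. The counterexamples come from twisted elliptic modular surfaces. No rank is computed, and the finiteness of $\Sha$ is not assumed.
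\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background to Cassels' question}

Let $E$ be an elliptic curve over a number field $K$. For a Galois module $M$, write $\Sha^1(K,M)$ for the group of classes in $H^1(K,M)$ that vanish at every place. The \textsf{Shafarevich--Tate group} $\Sha(E/K)=\Sha^1(K,E)$ is conjectured to be finite, so it should have no nonzero divisible elements. Its elements may nevertheless be divisible in the much larger \textsf{Weil--Ch\^atelet group} $H^1(K,E)$. While studying the pairing that now bears his name, Cassels asked whether they always are \cite[Problem 1.3]{Cas3}; that is, whether
\begin{equation}\label{eq:cassels}
\Sha(E/K)\subseteq mH^1(K,E)
\end{equation}
for every $m\ge1$.

Tate showed that \eqref{eq:cassels} holds when $m$ is prime \cite{Cas4}. Fifty years later Creutz showed that it can fail for $m=4$ and $m=9$ \cite{Cre13,Cre16}. For powers of a prime $p\ge5$ it is known when $K=\Q$, and when $p$ is large in terms of $[K:\Q]$. To our knowledge, no elliptic curve over any number field was known to violate \eqref{eq:cassels} at such a prime. Table~\ref{tab:history} summarizes the earlier work, and \cite{DP} is a detailed survey.

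\begin{table}[htbp]
\centering
\caption{Earlier work on Cassels' question}\label{tab:history}
\begin{tabularx}{\textwidth}{l X}
\toprule
\textbf{Reference} & \textbf{Result}\\
\midrule
Tate (1962) \cite{Cas4} & \eqref{eq:cassels} holds for prime $m$\\
\addlinespace
Bashmakov (1972) \cite{Bas} & Divisibility by powers of large primes for certain CM abelian varieties\\
\addlinespace
Dvornicich--Zannier (2001, 2007) \cite{DZ1,DZ2} & The group $\Hloc$, and the analogous problem for rational points\\
\addlinespace
Paladino--Ranieri--Viada (2012, 2014) \cite{PRV1,PRV2} & \eqref{eq:cassels} holds over $\Q$ for powers of $p\ge5$\\
\addlinespace
Creutz (2013) \cite{Cre13} & \eqref{eq:cassels} can fail for $m=4$; for abelian varieties of large dimension it can fail for every prime $m$\\
\addlinespace
\c{C}iperiani--Stix (2015) \cite{CS} & \eqref{eq:cassels} holds for powers of $p$ if $p$ is large in terms of $[K:\Q]$\\
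\addlinespace
Creutz (2016) \cite{Cre16} & \eqref{eq:cassels} can fail for $m=9$\\
\addlinespace
Ranieri (2018) \cite{Ran} & Galois images with $\Hloc\ne0$ for $p\ge5$\\
\addlinespace
Alessandr\`i--Paladino (2025) \cite{AP} & Vanishing criteria for $\Hloc$, and further images with $\Hloc\neq0$\\
\bottomrule
\end{tabularx}
\end{table}

\subsection{Locally trivial cohomology}

The positive results above rest on the vanishing of $\Sha^1(K,E[m])$. This group is bounded by the following group, studied by Dvornicich and Zannier \cite{DZ1}.

\begin{definition}
For a finite group $G$ and a $G$-module $V$, let $\Hloc(G,V)$ be the group of classes in $H^1(G,V)$ that restrict to zero on every cyclic subgroup of $G$.
\end{definition}

If $G$ is the image of Galois in $\GL(E[m])$, the Chebotarev density theorem gives
\begin{equation}\label{eq:chebotarev}
\Sha^1(K,E[m])\subseteq\Hloc(G,E[m]).
\end{equation}
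Creutz proved that \eqref{eq:cassels} fails exactly when some $\tau\in\Sha^1(K,E[m])$ has image in $\Sha(E/K)$ outside the maximal divisible subgroup \cite[Theorem 3]{Cre13}.

A nonzero $\tau$ is therefore not enough, since it may be the Kummer class of a rational point. Indeed, Dvornicich and Zannier \cite{DZ2} obtain counterexamples for rational points by enlarging $K$ until this happens. Creutz excludes it for his curves over $\Q$ because their ranks are $0$ and the relevant part of $\Sha$ is known to be finite. For large $p$ the field $K$ must have large degree, and such information is not available.

\subsection{Three questions about divisibility}

The first question is Cassels', asked for one integer at a time.

\begin{question}\label{q:which_m}
For which $m$ does \eqref{eq:cassels} hold for every elliptic curve over every number field?
\end{question}

The other two concern the cause and the size of a failure.

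\begin{question}\label{q:criterion}
Can a restriction on the Galois image force \eqref{eq:cassels} without forcing $\Hloc$ to vanish?
\end{question}

\begin{question}\label{q:bounded}
For a given prime $p$, is there an integer $c$ such that $p^c\,\Sha(E/K)\subseteq p^nH^1(K,E)$ for all $E$, $K$ and $n$?
\end{question}

\subsection{Answers to the three questions}

Question~\ref{q:which_m} has the following complete answer.

\begin{theorem}\label{thm:squarefree}
Let $m\ge1$. The inclusion $\Sha(E/K)\subseteq mH^1(K,E)$ holds for every elliptic curve $E$ over every number field $K$ if and only if $m$ is squarefree.
\end{theorem}

The new content is a counterexample for $m=p^2$, for every prime $p\ge5$. At these primes we also answer Questions~\ref{q:criterion} and~\ref{q:bounded}, both negatively.

\begin{theorem}\label{thm:criterion}
Let $N$ be a power of a prime $p\ge5$, let $V=(\Z/N\Z)^2$, and let $G\subseteq\GL(V)$ be a subgroup. The following are equivalent.
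\begin{enumerate}
\item $\Sha(E/K)\subseteq NH^1(K,E)$ for every elliptic curve $E$ over a number field $K$ whose mod $N$ Galois image is conjugate to a subgroup of $G$.
\item $\Hloc(H,V)=0$ for every subgroup $H\subseteq G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:unbounded}
For every prime $p\ge5$ and every $r\ge1$ there are a number field $K$, an elliptic curve $E/K$, and a class $\sigma\in\Sha(E/K)$ such that $p^{r-1}\sigma\notin p^{2r}H^1(K,E)$.
\end{theorem}

All three follow from the next result. It says that every class in $\Hloc$ of a $p$-group is detected, with its full order, by the Cassels--Tate pairing $\langle\ ,\ \rangle$ of some elliptic curve.

\begin{theorem}\label{thm:main}
Let $N$ be a power of a prime $p\ge5$, let $V=(\Z/N\Z)^2$, and let $G\subseteq\GL(V)$ be a $p$-group. Let $\tau\in\Hloc(G,V)$ have order $q>1$. Then there are infinitely many pairs $(K,E)$, with $K$ a number field of bounded degree and $E/K$ an elliptic curve, having distinct $j$-invariants and the following properties.
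\begin{enumerate}
\item In a suitable basis, Galois acts on $E[N]$ through $G$, and the pullback of $\tau$ lies in $\Sha^1(K,E[N])$.
\item If $[C]\in\Sha(E/K)$ is the image of this pullback, there is $\sigma\in\Sha(E/K)$ such that $\langle\sigma,[C]\rangle$ has order $q$.
\end{enumerate}
In particular $(q/p)\sigma\notin NH^1(K,E)$.
\end{theorem}

\begin{remark}
Only finitely many CM $j$-invariants have bounded degree, so almost all of these curves are without complex multiplication. We do not compute the bound on $[K:\Q]$. By \cite{CS} it must tend to infinity with $p$.
\end{remark}

To prove Theorem~\ref{thm:main} we let $E$ vary over the modular curve $B$ attached to $G$. The torsors $C$ then form a surface $X\to B$, and the argument has three parts.
\begin{itemize}
\item The transcendental cohomology of $X$ comes from cusp forms of weight $3$. This gives a single Galois element $g$ that fixes only algebraic classes in $H^2(\Xbar,\Z_p(1))$. Shioda's theorem on sections of modular surfaces shows that these classes have fibre degree divisible by $q$.
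\item Poincar\'e duality turns this divisibility into a Brauer class on $X$ that is ramified along just one fibre, with a constant residue of order $q$.
\item We choose a closed fibre that meets the ramified fibre at exactly one good prime. On it the local invariants of the Brauer class sum to an element of order $q$, and this sum is a value of the Cassels--Tate pairing.
\end{itemize}
The second part is modelled on Saito's relation \cite{Sai} between Frobenius-invariant classes over a finite field and the Brauer--Manin obstruction. The third uses the idea behind Harari's formal lemma \cite{Har}, that a ramified Brauer class can be made to contribute at one auxiliary prime.

Section~\ref{sec:prelim} recalls what we need about the pairing and proves a local lemma. Section~\ref{sec:fibration} carries out the last two parts for an arbitrary genus one fibration. Theorem~\ref{thm:main} is proved in Section~\ref{sec:modular}, and Theorems~\ref{thm:squarefree}--\ref{thm:unbounded} in Section~\ref{sec:answers}.

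\section{Preliminaries}\label{sec:prelim}

We write $\Gal_k$ for the absolute Galois group of a field $k\subseteq\Qbar$, and $\Xbar=X\times_k\Qbar$ for a $k$-variety $X$. All cohomology of schemes is \'etale.

\subsection{The Cassels--Tate pairing}

\begin{theorem}[{Creutz \cite[Theorem 4]{Cre13}}]\label{thm:creutz}
Let $E$ be an elliptic curve over a number field $K$. A class $\sigma\in\Sha(E/K)$ lies in $mH^1(K,E)$ if and only if it is orthogonal to the image of $\Sha^1(K,E[m])\to\Sha(E/K)$.
\end{theorem}

We use Manin's description of the pairing in the following form.

\begin{lemma}\label{lem:manin}
Let $K$ be totally imaginary, let $[C]\in\Sha(E/K)$, and let $\alpha\in\Br(C)$. Suppose that for each place $w$ the value $i_w=\inv_w\alpha(y)$ is independent of $y\in C(K_w)$. Then there is $\sigma\in\Sha(E/K)$ with $\langle\sigma,[C]\rangle=\pm\sum_wi_w$.
\end{lemma}

\begin{proof}
By Tsen's theorem $\Br(\overline C)=0$, so $\alpha$ has an image in $H^1(K,\Pic\overline C)$. Since $H^1(K,\Z)=0$, this image comes from some $\sigma\in H^1(K,\Pic^0\overline C)=H^1(K,E)$.

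For a finite place $w$ and $y,y'\in C(K_w)$, the difference $\inv_w\alpha(y)-\inv_w\alpha(y')$ is, up to sign, the Tate pairing of $y-y'\in E(K_w)$ with $\sigma_w$ \cite{Lic}. So $\sigma_w=0$ by Tate local duality, and $\sigma\in\Sha(E/K)$. The formula is now Manin's theorem \cite{Man}; see \cite[Theorem 6.2.3]{Sko}.
\end{proof}

\subsection{Local triviality away from $p$}

\begin{lemma}\label{lem:local}
Let $N$ be a power of a prime $p\ge5$, and let $E$ be an elliptic curve over a finite extension $K_w$ of $\Q_\ell$, where $\ell\ne p$. If $D=\Gal(K_w(E[N])/K_w)$ is a $p$-group, then $\Hloc(D,E[N])=0$.
\end{lemma}

\begin{proof}
If $j(E)$ is integral, inertia acts on $V=E[N]$ through a group of order dividing $24$, hence trivially. Then $D$ is cyclic and the claim is clear.

Otherwise $E$ is the twist of a Tate curve by a character of order at most $2$. This character is a quotient of $E[p]$, so it is trivial. Thus $V$ has a submodule $W\cong\mu_N$ such that $D$ acts trivially on $V/W$. The character $\chi$ of $D$ on $W$ is congruent to $1$ modulo $p$.

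Let the cocycle $c$ represent a class in $\Hloc(D,V)$. Then $c(d)\in(d-1)V\subseteq W$ for all $d\in D$. Put
\[
z(d)=(d-1,\,c(d))\in\Hom(V,W)\oplus W,\qquad\text{so that}\qquad z(de)=z(d)+\chi(d)z(e).
\]
We have $z(e^i)=(1+\chi(e)+\dots+\chi(e)^{i-1})z(e)$. As $p$ is odd and $\chi(e)\equiv1\pmod p$, the coefficient takes every value in $\Z/N\Z$ as $i$ varies. Choosing it to be $\chi(d)^{-1}$ gives $z(de^i)=z(d)+z(e)$. Hence $z(D)$ is a subgroup.

Since $D$ acts faithfully on $V$, this subgroup is the graph of a homomorphism from a subgroup of $\Hom(V,W)$ to $W$. The $\Z/N\Z$-module $W$ is injective, so the homomorphism extends to $\Hom(V,W)$. It is therefore evaluation at some $v\in V$, and $c(d)=(d-1)v$ for all $d$.
\end{proof}

\section{Brauer classes ramified along one fibre}\label{sec:fibration}

In this section $k_0$ is a totally imaginary number field and $q>1$ is a power of a prime $p$. Let $X$ be a surface and $B$ a curve over $k_0$, both smooth, projective and geometrically integral. Let $\pi\colon X\to B$ be a morphism whose generic fibre is a smooth geometrically integral curve of genus one. We fix $b_0\in B(k_0)$ with smooth fibre $F$, and put
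\[
\Lambda=H^2(\Xbar,\Z_p(1))/\text{torsion}.
\]
By the \textsf{residue} of a class along $F$ we mean its image under the boundary map of the Gysin sequence; see \cite[Chapters 2 and 3]{CTS}.

\subsection{Construction of the class}

\begin{proposition}\label{prop:class}
Let $g\in\Gal_{k_0}$ be an element on which the $p$-adic cyclotomic character takes a value of infinite order. Suppose that
\begin{equation}\label{eq:degrees}
x\cdot[F]\in q\Z_p\qquad\text{for all }x\in\Lambda^g.
\end{equation}
Then there are a finite extension $k/k_0$ fixed by $g$, a surjective character $a\colon\Gal_k\to\frac1q\Z/\Z$, and a class $\alpha\in\Br((X\smallsetminus F)_k)$ of $p$-power order whose residue along $F_k$ is the constant class $a$.
\end{proposition}

\begin{proof}
The submodule $\Lambda^g$ is saturated in $\Lambda$, and $\Lambda$ is unimodular by Poincar\'e duality. By \eqref{eq:degrees} there is therefore $\lambda\in\Lambda$ with $x\cdot\lambda=x\cdot[F]/q$ for all $x\in\Lambda^g$. Since $g$ is an isometry, the orthogonal complement of $\Lambda^g$ in $\Lambda\otimes\Q_p$ is the image of $g-1$. Thus $[F]/q-\lambda\in(g-1)(\Lambda\otimes\Q_p)$, and so
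\begin{equation}\label{eq:coboundary}
\tfrac1q[F]\in(g-1)\,H^2(\Xbar,\Q_p/\Z_p(1)).
\end{equation}

Let $\Gamma$ be the closed subgroup generated by $g$, and let $\Omega$ be its fixed field. The hypothesis on the cyclotomic character shows that $\Gamma$ is the product of $\Z_p$ and a group of order prime to $p$. So $\Gamma$ has $p$-cohomological dimension $1$, and it has a character $a$ with $a(g)=1/q$. Consider the Gysin sequence
\[
H^2((X\smallsetminus F)_\Omega,\Q_p/\Z_p(1))\longrightarrow H^1(F_\Omega,\Q_p/\Z_p)\longrightarrow H^3(X_\Omega,\Q_p/\Z_p(1)).
\]
By the projection formula, the second map sends the constant class $a$ to $\pm a\cup[F]$. This class vanishes on $\Xbar$. The Hochschild--Serre spectral sequence identifies the group of classes in degree $3$ that vanish on $\Xbar$ with
\[
H^1\bigl(\Gamma,H^2(\Xbar,\Q_p/\Z_p(1))\bigr),
\]
and $a\cup[F]$ corresponds, up to sign, to the cocycle $\gamma\mapsto a(\gamma)[F]$. A continuous cocycle on $\Gamma$ is determined by its value at $g$, so this one is a coboundary by \eqref{eq:coboundary}.

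Hence $a$ is the residue of a class on $(X\smallsetminus F)_\Omega$. Now $\Omega$ is a union of finite extensions of $k_0$, and \'etale cohomology commutes with this limit. So the class, the character $a$ with values in $\frac1q\Z/\Z$, and the equality of residues all descend to a finite extension $k\subset\Omega$. Take $\alpha$ to be the image of the class in the Brauer group.
\end{proof}

\subsection{Evaluation on closed fibres}

\begin{proposition}\label{prop:fibres}
Let $k$, $a$ and $\alpha$ be as in Proposition~\ref{prop:class}. Let $U\subset B_k$ be a dense open set over which $\pi$ is smooth, and let $Z\to U$ be a connected finite \'etale cover. Then there are infinitely many closed points $b\in U$, of bounded degree, such that the following hold with $K=k(b)$.
\begin{enumerate}
\item For every place $w\mid p$ of $K$, the point $b$ lifts to $Z(K_w)$.
\item There are a place $w_0$ of $K$ and an element $i_0\in\Q/\Z$ of order $q$ such that, for all places $w$ and all $y\in X_b(K_w)$,
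\[
\inv_w\alpha(y)=\begin{cases}i_0&\text{if }w=w_0,\\0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $k$, and we are free to shrink $U$ and to replace $Z$ by a further cover. By Tsen's theorem, $\alpha$ vanishes on the generic fibre of $\pi$ after a finite extension of $k(B)$. The Brauer group of a regular integral scheme injects into that of its function field. We may therefore assume that $b_0\notin U$ and that
\begin{equation}\label{eq:killed}
\alpha\text{ pulls back to zero on }X\times_BZ.
\end{equation}

\smallskip\noindent\textbf{Step 1. Find points of $U$ that lift to $Z$.}
We claim that infinitely many closed points $P\in U$ lift to $Z(k(P))$. Choose $x\in k(B)$ and $u\in k(Z)$, both transcendental over $k$, with $k(Z)=k(x,u)$. Let $f(u,T)$ be the minimal polynomial of $x$ over $k(u)$, of degree $e=[k(Z):k(u)]$. By Hilbert irreducibility, $f(s,T)$ is irreducible for infinitely many $s\in k$.

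For all but finitely many such $s$ there is a closed point $z\in Z$ with $u(z)=s$ and $f(s,x(z))=0$. Then $[k(z):k]\le e=[k(x(z)):k]$, so $k(z)=k(x(z))$. If $P$ is the image of $z$ in $U$, then $x(z)\in k(P)$, and hence $k(z)=k(P)$.

\smallskip\noindent\textbf{Step 2. Choose a pencil.}
Let $D$ be a sum of distinct points $P$ as in Step 1, of degree large enough that $\cO(D)$ is very ample. As $k$ is infinite, $\cO(D)$ has a section with a simple zero at $b_0$ and no zero on $D$. Dividing the canonical section by this one gives a finite map
\[
t\colon B\to\PP^1
\]
with zero divisor exactly $D$ and a simple pole at $b_0$. In particular $t$ is \'etale above $0$ and at $b_0$.

\smallskip\noindent\textbf{Step 3. Spread out.}
Choose a finite set $S$ of places of $k$, containing those above $p$ and $\infty$, such that the following hold over $R=\cO_{k,S}$.
\begin{itemize}
\item The maps $\pi$ and $t$ extend to morphisms $\mathcal X\to\mathcal B\to\PP^1_R$, with $\mathcal X$ and $\mathcal B$ smooth and proper over $R$.
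\item The map $t$ is \'etale along the section of $\mathcal B$ that extends $b_0$, and the preimage $\mathcal F\subset\mathcal X$ of this section is smooth over $R$.
\item The character $a$ is unramified outside $S$, and $\alpha$ extends to a class on $\mathcal X\smallsetminus\mathcal F$ with residue $a$.
\end{itemize}

\smallskip\noindent\textbf{Step 4. Choose a fibre of the pencil.}
By the Chebotarev density theorem there is a place $v_0\notin S$ such that $a(\Frob_{v_0})$ has order $q$. By the Chinese remainder theorem there are infinitely many $c\in k$ such that
\[
\ord_{v_0}(c)=-1,\qquad \ord_v(c)\ge0\quad\text{for }v\notin S\cup\{v_0\},
\]
and $c$ is as close to $0$ as we wish at each finite place in $S$. Discarding finitely many, we may assume that $t^{-1}(c)$ is reduced and contained in $U$.

The tower $Z\to U\to\PP^1$ is finite \'etale over a Zariski neighbourhood of $0$. By Krasner's lemma its fibre over $c$ is $k_v$-isomorphic to its fibre over $0$, once $c$ is close enough to $0$ at $v$. Every point of $t^{-1}(0)=D$ lifts to $Z$ over its residue field. Consequently
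\begin{equation}\label{eq:lifts}
\text{every }b\in t^{-1}(c)\text{ lifts to }Z(k(b)_w)\text{ for every place }w\text{ above }S.
\end{equation}
At the infinite places this is automatic, as they are complex.

Now consider the pairs $(b,w)$, with $b\in t^{-1}(c)$ and $w$ a place of $k(b)$ not above $S$, such that $b$ and $b_0$ have the same reduction at $w$. For such a pair $c=t(b)$ reduces to $\infty$, so $w$ lies above $v_0$. The map $t$ is \'etale at the reduction of $b_0$ modulo $v_0$, so it identifies the completed local ring of $\mathcal B$ there with that of $\PP^1_R$ at the reduction of $\infty$. Hence there is exactly one such pair $(b,w_0)$, and it satisfies $k(b)_{w_0}=k_{v_0}$.

We take this point $b$ and put $K=k(b)$. Its degree is at most $\deg t$, and distinct values of $c$ give distinct points. Property (1) follows from \eqref{eq:lifts}.

\smallskip\noindent\textbf{Step 5. Compute the local invariants.}
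Let $y\in X_b(K_w)$. If $w$ lies above $S$, then $y$ lifts to a $K_w$-point of $X\times_BZ$ by \eqref{eq:lifts}, and $\alpha(y)=0$ by \eqref{eq:killed}.

Otherwise $y$ extends to a point of $\mathcal X(\cO_w)$. If $w\ne w_0$, this point avoids $\mathcal F$, so $\alpha(y)$ comes from $\Br(\cO_w)=0$. If $w=w_0$, the function $1/t$ is a local equation for $\mathcal F$ at the reduction of $y$, and its value $1/c$ at $y$ is a uniformizer. So the point meets $\mathcal F$ transversally. By functoriality of residues, the residue of $\alpha(y)\in\Br(k_{v_0})$ is the character of the residue field induced by $a$. Thus $\inv_{w_0}\alpha(y)=\pm a(\Frob_{v_0})$, with a sign that depends only on conventions. This proves (2).
\end{proof}

\section{Twisted elliptic modular surfaces}\label{sec:modular}

This section proves Theorem~\ref{thm:main}. We keep its notation.

\subsection*{Step 1. Construct the surface}

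Let $Y(N)$ be the moduli scheme over $\Q$ of elliptic curves with a basis of the $N$-torsion, and let $\cE(N)\to Y(N)$ be the universal curve. The scheme $Y(N)$ is connected, and its field of constants is $\Q(\mu_N)$. The $p$-group $G$ acts freely on it, because an elliptic curve in characteristic $0$ has no automorphism of order $p\ge5$.

The quotient $B^\circ=Y(N)/G$ is a geometrically integral curve over
\[
k_G=\Q(\mu_N)^{\det G}\supseteq\Q(\mu_p).
\]
It carries the elliptic curve $\cE=\cE(N)/G$, and $\cE[N]$ is the local system attached to the $G$-module $V$. So $\tau$ defines a class in $H^1(B^\circ,\cE[N])$, and hence an $\cE$-torsor $X^\circ\to B^\circ$. This torsor becomes trivial over $Y(N)$, which gives a finite \'etale map $\cE(N)\to X^\circ$ over $k_G$. Let $\pi\colon X\to B$ be a smooth projective compactification of $X^\circ\to B^\circ$.

By Hilbert irreducibility, applied to any nonconstant map $B\to\PP^1$, there is a closed point $b_0\in B^\circ$ whose residue field $k_0$ is linearly disjoint from $\Q(\mu_N)$ over $k_G$. After base change to $k_0$ we are in the setting of Section~\ref{sec:fibration}.

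\subsection*{Step 2. Choose the Galois element}

For a smooth projective surface $\mathcal S$ over $\Qbar$, possibly disconnected, put
\[
T(\mathcal S)=H^2(\mathcal S,\Q_p(1))/(\NS(\mathcal S)\otimes\Q_p).
\]

\begin{lemma}\label{lem:g}
There is $g\in\Gal_{k_0}$ such that
\begin{enumerate}
\item the image of $g$ generates $\Gal(\Q(\mu_N)/k_G)$;
\item the $p$-adic cyclotomic character takes a value of infinite order on $g$;
\item $g$ has no nonzero fixed vector in $T(\Xbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the minimal regular model of $f\colon\cE(N)\to Y(N)$ over the compactified modular curve, base changed from $\Q$ to $\Qbar$. The space $T$ is a birational invariant, and pullback by a generically finite dominant map is injective on it. So $T(\Xbar)$ embeds in $T(\mathcal S)$ as a $\Gal_{k_0}$-module. By the Leray spectral sequence, $T(\mathcal S)$ is a subquotient of the parabolic cohomology
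\[
H^1_{\mathrm{par}}\bigl(Y(N)_{\Qbar},R^1f_*\Q_p\bigr)(1).
\]

Up to duality and a Tate twist, the irreducible constituents $\rho$ of this $\Gal_\Q$-module over $\Qbar_p$ are the two-dimensional representations attached to newforms of weight $3$ \cite{Del,Rib}. With the twist used here, $\det\rho$ has finite order. The Hodge--Tate weights of $\rho$ are $1$ and $-1$ \cite{Fal}, so its image in $\PGL_2$ is infinite. Since $\rho$ is irreducible, the Zariski closure of this image is either $\PGL_2$ or the normalizer of a maximal torus.

In the second case the torus determines a quadratic field. Let $k_1$ be the compositum of $k_0$ with these finitely many quadratic fields. For each $\rho$, the projective image of any nonempty open subset of $\Gal_{k_1}$ is then Zariski dense in $\PGL_2$ or in a maximal torus. So $(\Tr\rho)^2/\det\rho$ takes infinitely many values on every such open set.

On the other hand, if $\rho(g)$ has the eigenvalue $1$, then
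\[
\frac{(\Tr\rho(g))^2}{\det\rho(g)}=\frac{(1+\det\rho(g))^2}{\det\rho(g)},
\]
which lies in a finite set. The elements of $\Gal_{k_1}$ violating (3) thus lie in a closed nowhere dense set. The same is true of those violating (2).

Finally, $\Gal(\Q(\mu_N)/k_G)$ is a cyclic $p$-group and $[k_1:k_0]$ is a power of $2$. By the choice of $k_0$, condition (1) therefore defines a nonempty open subset of $\Gal_{k_1}$. Some element of it satisfies (2) and (3).
\end{proof}

\subsection*{Step 3. Find the fibre degrees of the invariant classes}

\begin{lemma}\label{lem:degrees}
For $g$ as in Lemma~\ref{lem:g}, every $x\in\Lambda^g$ satisfies $x\cdot[F]\in q\Z_p$.
\end{lemma}

\begin{proof}
Write $\Num(\Xbar)$ for $\NS(\Xbar)$ modulo torsion. By the Kummer sequence, the quotient of $\Lambda$ by $\Num(\Xbar)\otimes\Z_p$ is torsion-free, so it embeds in $T(\Xbar)$. Lemma~\ref{lem:g}(3) then gives $\Lambda^g=\Num(\Xbar)^g\otimes\Z_p$. It suffices to take a divisor $\Delta$ on $\Xbar$ with $g\Delta-\Delta$ numerically trivial, and to show that $q$ divides $e=\Delta\cdot F$.

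We first note that a numerically trivial line bundle $L$ on $\Xbar$ is trivial on the generic fibre. The $j$-invariant of the fibration is nonconstant, so $\chi(\cO_{\Xbar})>0$. Riemann--Roch gives $\chi(L(nF))=\chi(\cO_{\Xbar})$, and Serre duality gives $H^2(\Xbar,L(nF))=0$ for large $n$. Thus $L(nF)$ has a nonzero section. Its divisor has degree $0$ on the fibres and so is vertical, which proves the assertion.

Let $\Omega$ be the fixed field of $g$, and let $X_\eta$ be the generic fibre of $\pi$ over $\Omega(B)$. By the last paragraph, the class of $\Delta$ on the generic fibre is fixed by $g$. It therefore defines an $\Omega(B)$-point of $\Pic^e_{X_\eta}$. This torsor represents $e[X_\eta]$, so $e[X_\eta]=0$ in $H^1(\Omega(B),\cE)$. It follows that the image of $e\tau$ in $H^1(\Omega(B),\cE[N])$ is the Kummer class of a point $P\in\cE(\Omega(B))$.

By Lemma~\ref{lem:g}(1) we have $\Omega\cap\Q(\mu_N)=k_G$. So $Y(N)\times_{k_G}\Omega$ is connected, and its function field $M$ has Galois group $G$ over $\Omega(B)$. The class $e\tau$ vanishes over $M$, so $P=NP'$ with $P'\in\cE(M)$. The field $M$ embeds in the function field of a component of $Y(N)_{\mathbb C}$. Shioda proved that for $N\ge3$ the Mordell--Weil group of the universal curve over that field is exactly its $N$-torsion \cite[\S5]{Shi}. Hence $P=0$.

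Inflation $H^1(G,V)\to H^1(\Omega(B),\cE[N])$ is injective. So $e\tau=0$, and $q$ divides $e$.
\end{proof}

\subsection*{Step 4. Specialize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:g} and~\ref{lem:degrees}, Proposition~\ref{prop:class} applies and gives $k$, $a$ and $\alpha$. We apply Proposition~\ref{prop:fibres} with $U=B^\circ_k$ and $Z=Y(N)\times_{k_G}k$. This cover is connected because $k\subset\Omega$.

Let $b$ be one of the resulting points, and put $K=k(b)$, $E=\cE_b$ and $C=X_b$. The degrees $[K:\Q]$ are bounded. Infinitely many $j$-invariants occur, since $j\colon B\to\PP^1$ is finite. The action on $E[N]$ is given by a homomorphism $\Gal_K\to G$, and $[C]$ is the image in $H^1(K,E)$ of the pullback $\tau_b$ of $\tau$.

We check that $\tau_b$ vanishes at every place $w$. The infinite places are complex. If $w\mid p$, then $b$ lifts to $Y(N)(K_w)$, so the decomposition group has trivial image in $G$. At any other place, let $D\subseteq G$ be the image of the decomposition group. The restriction of $\tau$ to $D$ lies in $\Hloc(D,V)$, which is zero by Lemma~\ref{lem:local}. This proves (1), and shows that $[C]\in\Sha(E/K)$.

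By Proposition~\ref{prop:fibres}(2), the restriction of $\alpha$ to $C$ satisfies the hypothesis of Lemma~\ref{lem:manin}, and its local invariants sum to an element of order $q$. This gives (2). The class $(q/p)\sigma$ is then not orthogonal to $[C]$, so it is not in $NH^1(K,E)$ by Theorem~\ref{thm:creutz}.
\end{proof}

\section{Failure of divisibility at every prime}\label{sec:answers}

It remains to supply classes in $\Hloc$. Examples of the following kind go back to Dvornicich and Zannier \cite{DZ1}.

\begin{lemma}\label{lem:group}
Let $q>1$ be a power of an odd prime $p$, and let $V=(\Z/q^2\Z)^2$. There is a $p$-group $G\subseteq\GL(V)$ such that $\Hloc(G,V)$ has an element of order $q$.
\end{lemma}

\begin{proof}
Let $\cO$ be the ring of integers of the unramified quadratic extension of $\Q_p$, and identify $V$ with $\cO/q^2\cO$. Let $G=\{1+qx:x\in\cO/q\cO\}$ act by multiplication. The map
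\[
c(1+qx)=q\Tr_{\cO/\Z_p}(x)
\]
is a homomorphism from $G$ to $qV$, on which $G$ acts trivially. So it is a cocycle killed by $q$.

If $x=p^iu$ with $u$ a unit, then $\Tr(x)\in p^i\cO=x\cO$. Thus $c(d)\in(d-1)V$ for each $d\in G$, and the class of $c$ lies in $\Hloc(G,V)$.

Suppose that $ec$ is a coboundary. Then there is $v\in\cO$ with $e\Tr(x)\equiv xv\pmod q$ for all $x$. Taking $x$ to be a unit of trace zero gives $v\equiv0$. Taking $x=1$ then gives $q\mid e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
Apply Theorem~\ref{thm:main} to the class of Lemma~\ref{lem:group}, with $q=p^r$ and $N=p^{2r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squarefree}]
An element of an abelian group that is divisible by two coprime integers is divisible by their product. So Tate's result for primes \cite{Cas4} gives \eqref{eq:cassels} for all squarefree $m$.

If $p^2\mid m$, then $mH^1(K,E)\subseteq p^2H^1(K,E)$, and it is enough to find a counterexample for $p^2$. For $p=2$ and $p=3$ these are Creutz's curves over $\Q$ \cite{Cre13,Cre16}. For $p\ge5$, take $r=1$ in Theorem~\ref{thm:unbounded}.
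\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If (2) holds, then $\Sha^1(K,E[N])=0$ by \eqref{eq:chebotarev}, and (1) follows from Theorem~\ref{thm:creutz}. Conversely, suppose that $\Hloc(H,V)\ne0$ for some $H\subseteq G$. Restriction to a Sylow $p$-subgroup $H_p$ is injective on $H^1(H,V)$, so $\Hloc(H_p,V)\ne0$. Theorem~\ref{thm:main}, applied to $H_p$, gives a curve that violates (1).
\end{proof}

Our construction leaves open how small the field can be.

\begin{question}
For a prime $p\ge5$, what is the least degree of a number field $K$ over which some elliptic curve satisfies $\Sha(E/K)\not\subseteq p^2H^1(K,E)$?
\end{question}

\end{document}
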